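\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Mean Curvature Flow from Non-Isolated Singularities]{Mean Curvature Flow from \\ Non-Isolated Conical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We decide whether Ilmanen's resolution of point singularities extends to hypersurfaces with curved singular edges and vertices. In $\R^3$ it does: the outermost flows are smooth for a short time, they are modeled on the outermost expanders, and instant fattening occurs if and only if some tangent cone fattens. In $\R^N$, $N\ge4$, each of these three assertions fails. They remain true under a linear stability condition along the edges.
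\end{abstract}
\maketitle

\section*{Introduction}
A family of hypersurfaces in $\R^N$, $N=n+1$, moves by mean curvature if its normal velocity equals $-H$. From a singular initial hypersurface there may be several such motions. All of them are contained in the \emph{level set flow} $F_t$ of \cite{CGG,ES}, and non-uniqueness shows up as \emph{fattening}: the level set flow of a hypersurface acquires interior points. If the hypersurface bounds a closed set $K$, and $K^*$ is the closure of the complement, then the extreme evolutions are the \emph{outermost flows} $\pa F_t(K)$ and $\pa F_t(K^*)$. For a closed cone $\cC$, scaling gives
\[
F_t(\cC)=\sqrt t\,E(\cC),\qquad E(\cC):=F_1(\cC).
\]
The boundary $\Sigma(\cC):=\pa E(\cC)$ is called the \emph{outermost expander}. Where it is smooth, it solves
\begin{equation}\label{expander}
H+\tfrac12\,x\cdot\nu=0,
\end{equation}
with $\nu$ the outer normal and $H=\operatorname{div}\nu$. The Jacobi operator of this equation is
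\[
L=\Delta_\Sigma+\tfrac12\,x\cdot\nabla_\Sigma+|A|^2-\tfrac12 .
\]

Smooth short-time existence is known for hypersurfaces that are locally Lipschitz graphs \cite{EH2} or Reifenberg flat \cite{Her}. Fattening occurs for a figure eight \cite{ES} and for wide double cones in $\R^3$ \cite{ACI}. Outermost expanders of cones with smooth link are smooth for $N\le7$; see \cite{IlmL} and \cite[Theorem 8.21]{CCMS}. Ilmanen's conjecture on the resolution of point singularities \cite[Problem 16]{IlmP} is the subject of the work of Chodosh, Daniels-Holgate and Schulze \cite{CDS}, which is the closest to ours. For $N\le 7$ and a hypersurface with \emph{isolated} conical singularities, their theorems make three assertions:
\begin{itemize}
\item[(R1)] the outermost flows are smooth for a short time;
\item[(R2)] their forward blow-ups are the outermost expanders of the tangent cones;
\item[(R3)] the level set flow fattens instantly if and only if some tangent cone fattens.
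\end{itemize}

Most singular hypersurfaces that one meets have non-isolated singularities. Examples are immersed surfaces with double curves and triple points, and curvilinear polyhedra. We ask whether (R1)--(R3) hold for such hypersurfaces; to our knowledge this question has been open. The answer is yes for $N=3$ and no for every $N\ge4$. Two features are absent in the isolated case. A singular point cannot be surrounded by a region in which the flow is already known to be smooth. Moreover, the tangent cone varies along a curved edge, and its outermost expander may jump.

From \cite{CDS} we take the idea of turning the stability of outermost expanders into barriers. Our barriers are localized by an exponential cut-off which needs no lateral boundary information. They are constructed by an induction over tangent cones in the manner of Federer's dimension reduction.

In Section \ref{sec:main} we state the results. In Section \ref{sec:lin} we reduce lower bounds for the level set flow to a linear differential inequality, which is solved in Section \ref{sec:linear}. The induction is carried out in Section \ref{sec:ind}, and Section \ref{sec:ex} contains the counterexamples. Two regularity statements are proved in the appendices.

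We close the introduction with notation and standard facts. Throughout, $N\ge3$. We write $X^{+r}$ for the closed $r$-neighborhood of $X$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. By $\eta_\ell$ we denote a radial mollifier supported in $B_\ell$. Limits of closed sets are Kuratowski limits. Smooth convergence of domains means locally smooth convergence of the boundaries, with multiplicity one and with matching sides.

A \emph{subflow}, or weak set flow, is a closed subset of space-time that stays disjoint from every smooth compact mean curvature flow from which it is initially disjoint. We use the following facts; see \cite{Giga,HW,Ilm}.
\begin{itemize}
\item[(F1)] $F_t(K)$ is the largest subflow starting in the closed set $K$. It is a semigroup and commutes with isometries, parabolic scaling and products with $\R^k$. Moreover, $F_t(K)\cup F_t(K^*)=\R^N$ and $F_t(K)\cap F_t(K^*)=F_t(\pa K)$.
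\item[(F2)] The distance between two subflows does not decrease. Comparison with spheres gives $F_t(K)\subset K^{+\sqrt{2nt}}$.
\item[(F3)] Upper limits and closures of unions of subflows are subflows. If $t_k\to t$ and $\limsup K_k\subset K$, then $\limsup F_{t_k}(K_k)\subset F_t(K)$.
\item[(F4)] For smooth $f$ put $\cN f=\pa_tf-\Delta f+\nabla^2f(\nu,\nu)$, $\nu=\nabla f/|\nabla f|$. Where $\nabla f=0$, take the minimum over all unit vectors $\nu$. If $\cN f>0$ on $\{f=0\}$, then $\{f\le0\}$ is a subflow.
\item[(F5)] Say that a closed set $X$ satisfies $(V_\kappa)$ if $H+\frac12x\cdot\nu\le\kappa$ at $x$ for every smooth domain that contains $X$ near a point $x\in X$ of its boundary. Then $\sqrt t\,X$ is a subflow if and only if $X$ satisfies $(V_0)$. If such an $X$ lies on one side of a connected smooth expander and touches it, then $X$ contains it; see \cite{Wh2}.
\end{itemize}

\section{Main results}\label{sec:main}
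A closed set $K\subset\R^N$ is \emph{conical} if it is the closure of its interior and every $x\in\pa K$ has a \emph{chart}. This is a $C^{1,\alpha}$-diffeomorphism $\Phi$, for some $\alpha\in(0,1)$, from a neighborhood of $x$ onto a neighborhood of $0$, with $\Phi(x)=0$ and $\nabla\Phi(x)=I$, which maps $K$ locally onto a closed cone $\cC_x$. We call $\cC_x$ the \emph{tangent cone} at $x$. The class contains all sets that are locally diffeomorphic to solid polyhedra. It also contains the sublevel sets of Morse functions at saddle values that are not local minimum values. If $K$ is conical, then so are $K^*$ and all $\cC_x$.

The \emph{spine} of a cone is the subspace of translations that preserve it. Its codimension is the \emph{depth} of the cone. Tangent cones at boundary points outside the spine have smaller depth. By Proposition \ref{prop:exp}, $\Sigma(\cC)$ is smooth whenever $\cC$ has depth at most $7$.

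\begin{definition}
A cone $\cC$ of depth at most $7$ is \emph{strictly stable} if there is a bounded smooth $\psi\ge0$ on $\Sigma(\cC)$ with $L\psi\le-1$. A cone of depth at most $7$ is \emph{admissible} if it is conical and all its iterated tangent cones, taken each time at a non-zero boundary point, are strictly stable.
\end{definition}

An admissible cone with non-trivial spine is strictly stable, since it is its own tangent cone along the spine. An admissible cone with trivial spine may be degenerate.

A family of closed sets $G_t$ is \emph{$c$-regular} in a region of $\R^N\times(0,\infty)$ if the following holds there: $G_t$ is a smooth domain whose boundary moves by mean curvature, and each boundary point is touched by an interior and an exterior ball of radius $c\sqrt t$. If no region is named, we mean all of $\R^N\times(0,\infty)$.

\begin{theorem}\label{thm:main}
Let $K\subset\R^N$ be a conical set with compact boundary whose tangent cones are admissible. Then there are $c,T>0$ such that the following holds.
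\begin{itemize}
\item[(i)] $F_t(K)$ is $c$-regular for $0<t\le T$. In particular, $\pa F_t(K)$ is a smooth embedded mean curvature flow with $|A|\le C/\sqrt t$. It tends to $\pa K$ in Hausdorff distance as $t\to0$.
\item[(ii)] For each $x\in\pa K$, $t^{-1/2}(F_t(K)-x)\to E(\cC_x)$ smoothly as $t\to0$.
\item[(iii)] Let the tangent cones of $K^*$ be admissible as well. If $F_1(\pa\cC_x)$ has interior points for some $x\in\pa K$, then so has $F_t(\pa K)$ for all $0<t\le T$. Otherwise
\[F_t(\pa K)=\pa F_t(K)=\pa F_t(K^*)\qquad\text{for }0<t\le T.\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Assertions (i)--(iii) hold for every compact conical set in $\R^3$. More generally, let $K\subset\R^N$ be compact and conical, and let each tangent cone have depth at most $2$ or be the epigraph of a Lipschitz function. Then (i)--(iii) hold. If $N\le7$, finitely many points may be exempted from this condition.
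\end{corollary}

In higher dimensions the stability assumption cannot be dropped.

\begin{theorem}\label{thm:ex}
For each $N\ge4$ there are compact conical sets $K_1,K_2\subset\R^N$, with $C^\infty$ charts and tangent cones of depth at most $4$, with the following properties.
\begin{itemize}
\item[(i)] $K_1$ is semialgebraic, and the boundary of its tangent cone $\cC_0$ at the origin fattens. Nevertheless, $F_t(\pa K_1)$ has no interior points for small $t$, and no limit of $t^{-1/2}F_t(K_1)$ as $t\to0$ equals $E(\cC_0)$.
\item[(ii)] There is no $T>0$ such that $F_t(K_2)$, $0<t\le T$, is a smooth family of smooth domains.
\end{itemize}
\end{theorem}

Thus $K_1$ violates (R2) and (R3), and $K_2$ violates (R1). We point out two limitations. Our charts impose a H\"older rate of convergence to the tangent cone, which is not part of the definition used in \cite{CDS}. Also, for $N\ge4$ and without admissibility, we do not know whether $\pa K$ can fatten instantly when none of its tangent cones fattens.

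\section{Linearization}\label{sec:lin}
Let $G_t$ be \emph{regular near $x_0$}, that is, $c$-regular in $B_{\delta_0}(x_0)\times(0,\delta_0^2)$ for some $c,\delta_0\in(0,1)$. Let $d$ be the signed distance to $\pa G_t$, negative inside. Fix an odd, smooth, non-decreasing function $\vartheta$ with $|\vartheta|\le1$ that is the identity on $[-c/4,c/4]$ and constant on $[c/2,\infty)$, and put
\[D=\sqrt t\,\vartheta(d/\sqrt t).\]
When several flows are compared, we use the same $\vartheta$ for all of them. After shrinking $\delta_0$, the interior estimates of \cite{EH2} give
\begin{equation}\label{bounds}
|\pa_t^j\nabla^kD|\le C_{jk}\,t^{(1-2j-k)/2}.
\end{equation}
For a function $w$ on space-time we set
\begin{align*}
[w]&=t^{-1/2}|w|+|\nabla w|+t^{1/2}|\nabla^2w|,\\
\cL w&=\pa_tw-\Delta w+\nabla^2w(\nabla D,\nabla D)-|\nabla^2D|^2w .
\end{align*}
On $\pa G_t$ the operator $\cL$ is the linearized mean curvature flow $\pa_t-\Delta_{\pa G_t}-|A|^2$, with the time derivative taken along the normal motion.

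\begin{lemma}\label{lem:taylor}
There are $q_0,C>0$ such that, at every point where $D+w=0$ and $[w]\le q_0$,
\[\sqrt t\,\big|\cN(D+w)-\cL w\big|\le C[w]^2 .\]
\end{lemma}
\begin{proof}
Near such a point $D=d$. If $\kappa_i$ are the principal curvatures at the nearest boundary point, then
\[
\pa_td-\Delta d=\sum_i\frac{d\,\kappa_i^2}{1+d\kappa_i}=-w|\nabla^2d|^2+O(w^2t^{-3/2}).
\]
The normal of the level set of $d+w$ is $\nu=\nabla d+O([w])$, and $\nabla^2d\,\nabla d=0$. Hence both $\nabla^2d(\nu,\nu)$ and $\nabla^2w(\nu,\nu)-\nabla^2w(\nabla d,\nabla d)$ are $O([w]^2t^{-1/2})$.
\end{proof}

\begin{definition}
Let $\beta\in[0,1)$ and $\omega=(|x-x_0|^2+t)^{\beta/2}$. A \emph{$\beta$-barrier} for $G_t$ at $x_0$ is a smooth function $\phi$ on some $B_\delta(x_0)\times(0,\delta^2)$ such that, with constants $c',C>0$,
\[
\phi\ge c'\sqrt t\,\omega,\qquad[\phi]+\sqrt t\,|\pa_t\phi|\le C\omega,\qquad\sqrt t\,\cL\phi\ge\omega\ \text{ where }|D|\le c'\sqrt t .
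\]
\end{definition}

Let $x_0=0$ and $\beta>0$, and let $\Phi$ be a local $C^{1,\beta}$-diffeomorphism with $\Phi(0)=0$ and $\nabla\Phi(0)=I$. Its mollification $\Phi_t=\Phi*\eta_{\sqrt t}$ satisfies
\begin{equation}\label{moll}
t^{-1/2}|\Phi_t-\Phi|+|\nabla\Phi_t-I|+t^{1/2}\big(|\nabla^2\Phi_t|+|\pa_t\Phi_t|\big)\le C\omega .
\end{equation}

\begin{proposition}\label{prop:lower}
In this situation let $G_t$ have a $\beta$-barrier at $0$, and put $G_0=\limsup_{t\to0}G_t$. Let $K$ be a closed set that contains $\Phi^{-1}(G_0)$ near $0$. Then there is $C$ such that, for $(x,t)$ near $(0,0)$,
\[D(\Phi(x),t)\le-C\sqrt t\,\omega\quad\Longrightarrow\quad x\in F_t(K).\]
\end{proposition}
\begin{proof}
On $\bar B_\delta\times(0,\delta^2]$ let
\[
\zeta=\sqrt t\,e^\lambda,\qquad\lambda=M-\frac{\delta^2-|x|^2}{2\delta\sqrt t},\qquad g=D+M\phi+\zeta,
\]
and put $f(x,t)=g(\Phi_t(x),t)$. We shall choose a small $\sigma>0$, then a large $M$, and finally $\delta$ so small that $M\omega\le\sigma$. Until these choices are made, constants $C$ do not depend on them.

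Since $D\ge-\sqrt t$, we have $\lambda\le0$ on $\{g\le0\}$. So this set does not meet $\pa B_\delta$. Moreover $\pa_t\lambda=(M-\lambda)/2t$, $|\nabla\lambda|\le t^{-1/2}$ and $|\nabla^2\lambda|\le C/t$. Therefore
\begin{equation}\label{zeta}
\pa_t\zeta\ge\frac{M\zeta}{2t},\qquad[\zeta]\le\frac{C\zeta}{\sqrt t}\le C\qquad\text{on }\{g\le0\}.
\end{equation}

We claim that $\cN f>0$ at every zero of $f$. If $\zeta\ge\sigma\sqrt t$ at the corresponding zero of $g$, then \eqref{bounds}, \eqref{moll} and \eqref{zeta} give $\sqrt t\,\cN f\ge M\sigma/2-C$. If $\zeta<\sigma\sqrt t$, put
\[q=M\omega+\zeta/\sqrt t\le2\sigma.\]
Then $[M\phi+\zeta]\le Cq$ and $|\nabla g|\ge1/2$. By \eqref{moll}, $\sqrt t\,\cN f$ and $\sqrt t\,\cN g$ differ by at most $C\omega$. Lemma \ref{lem:taylor} yields
\[
\sqrt t\,\cN f\ge(M-C)\,\omega+(M/2-C)\,\zeta/\sqrt t-Cq^2\ge q/2-Cq^2
\]
for large $M$. Choosing first $\sigma$ and then $M$ proves the claim.

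By (F4), $\{f\le0\}$ is a subflow. Its slices lie in $\Phi_t^{-1}(G_t\cap B_\delta)$, so their upper limit as $t\to0$ lies in $K$. By (F1) and (F3) they are contained in $F_t(K)$. The assertion follows from \eqref{moll}, because $M\phi+\zeta\le C\sqrt t\,\omega$ in $B_{\delta/2}$.
\end{proof}

If $\Phi$ is the identity, the computation works with $\phi$ and $\omega$ replaced by $0$. So, if $G_t$ is $c$-regular everywhere, there is $M=M(c,N)$ such that
\begin{equation}\label{flat}
Z^{p,\delta}_t=\{x\in B_\delta(p):D(x,t)+\zeta(x-p,t)\le0\}\subset G_t,\qquad0<t\le\delta^2,
\end{equation}
is a compact subflow for all $p\in\R^N$ and $\delta>0$. This will be used in Section \ref{sec:ex}.

\section{Linear Analysis}\label{sec:linear}
In this section $\cC$ is a cone, $\Sigma=\Sigma(\cC)$ and $x_0=0$. A direct computation shows that
\begin{equation}\label{selfsim}
\sqrt t\,\cL\big(t^{(1+\beta)/2}\psi(x/\sqrt t)\big)=t^{\beta/2}\big((\tfrac\beta2-L)\psi\big)(x/\sqrt t)\qquad\text{on }\sqrt t\,\Sigma .
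\end{equation}

\begin{lemma}\label{lem:super}
Let $F_t(\cC)$ be $c$-regular and $\beta\in[0,1)$. Suppose that a smooth function $\psi$ on $\Sigma$ satisfies $0\le\psi\le C\langle x\rangle^\beta$ and $(\frac\beta2-L)\psi\ge\langle x\rangle^\beta$. Then $F_t(\cC)$ has a $\beta$-barrier at $0$.
\end{lemma}
\begin{proof}
The inequality excludes zeros of $\psi$. So $\frac\beta2-L$ obeys the maximum principle on bounded subdomains of $\Sigma$. Solving Dirichlet problems on an exhaustion, we obtain $\tilde\psi$ with $0\le\tilde\psi\le\psi$ and $(\frac\beta2-L)\tilde\psi=\langle x\rangle^\beta$.

By \eqref{selfsim}, $\tilde\phi=t^{(1+\beta)/2}\tilde\psi(x/\sqrt t)$ solves $\sqrt t\,\cL\tilde\phi=\omega$ on $\sqrt t\,\Sigma$. This flow has bounded geometry at scale $\sqrt t$, so the interior parabolic Schauder estimates apply uniformly. Extend $\tilde\phi$ constantly along normals and cut it off in $c/4\le|d|/\sqrt t\le c/2$. Then
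\[|\pa_t^j\nabla^k\tilde\phi|\le C_{jk}\,\omega\,t^{(1-2j-k)/2}.\]
Hence $\sqrt t\,\cL\tilde\phi\ge\omega/2$ where $|D|/\sqrt t$ is small. For small $\eps>0$ the function $4(\tilde\phi+\eps\sqrt t\,\omega)$ is a $\beta$-barrier.
\end{proof}

\subsection{Edges}
\begin{proposition}\label{prop:edge}
If $\cC$ is strictly stable and $F_t(\cC)$ is $c$-regular, then $F_t(\cC)$ has a $\beta$-barrier at $0$ for every $\beta\in[0,1)$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:super} gives a $0$-barrier $\phi_0$. Let $\omega_R=(|x|^2+R^2t)^{\beta/2}$ with $R\ge1$. Then $\pa_t\omega_R\ge0$ and $\sqrt t\,|\nabla\omega_R|+t|\nabla^2\omega_R|\le C\omega_R/R$. Thus
\[\sqrt t\,\cL(\omega_R\phi_0)\ge(1-C/R)\,\omega_R\]
where $|D|/\sqrt t$ is small, and $2\omega_R\phi_0$ is a $\beta$-barrier for large $R$.
\end{proof}

\begin{lemma}\label{lem:examples}
Let $\cC$ be a conical cone of depth at most $7$. If $\cC$ is a Lipschitz epigraph or has depth at most $2$, then it is strictly stable.
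\end{lemma}
\begin{proof}
For a fixed vector $e$, the function $\nu\cdot e$ solves the linearized flow. So \eqref{selfsim} with $\beta=-1$ gives $L(\nu\cdot e)=-\frac12\nu\cdot e$.

If $\cC$ is a Lipschitz epigraph in direction $e$, then $\cC+v\subset\cC$ for all $v$ in an open cone around $e$. The same follows for $E(\cC)$. Hence $|\nu\cdot e|$ is bounded below on $\Sigma$, and a multiple of it serves as $\psi$.

A conical cone of depth at most $2$ is the product of $\R^{N-2}$ and a finite union of sectors. Each complete expanding curve in the plane is an entire Lipschitz graph over a line and is determined by its two asymptotic rays \cite{Hal}. By (F2), for the curves forming $\Sigma$ these rays bound the sectors. So $\Sigma$ has finitely many components, and we use a suitable $e$ on each.
\end{proof}

\subsection{Vertices}
At a vertex only weak stability is available. It suffices when $\beta>0$.

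\begin{proposition}\label{prop:vertex}
Let $N\le7$. Suppose that $F_t(\cC)$ is $c$-regular and has a $0$-barrier at every point of $\pa\cC\cap\pa B_1$. Then it has a $\beta$-barrier at $0$ for every $\beta\in(0,1)$.
\end{proposition}
\begin{proof}
Choose finitely many of the $0$-barriers $\phi_i$ and smooth functions $\chi_i(x)\ge0$, supported in their domains and in $\{1/2<|x|<2\}$, with $\sum\chi_i\ge1$ near $\pa\cC\cap\pa B_1$. For small $t$ the function $\phi_*=\sum\chi_i\phi_i$ satisfies
\[\sqrt t\,\cL\phi_*\ge\sum\chi_i-C\sqrt t\qquad\text{on }\sqrt t\,\Sigma.\]
For $R$ large and $|x|\ge R\sqrt t$ define
\[\phi_\infty(x,t)=\int_0^\infty\lambda^{\beta}\phi_*(x/\lambda,t/\lambda^2)\,d\lambda .\]
This function is parabolically homogeneous of degree $1+\beta$. On $\sqrt t\,\Sigma$ it is comparable to $\sqrt t\,|x|^\beta$, and $\sqrt t\,\cL\phi_\infty\ge c'|x|^\beta$. We set $t=1$, cut off in the core, and multiply by a constant. By \eqref{selfsim} this gives $\psi_1\ge0$ on $\Sigma$, comparable to $|x|^\beta$ at infinity, with
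\[(\tfrac\beta2-L)\psi_1\ge\langle x\rangle^\beta-h\qquad\text{for some }0\le h\in C_c^\infty(\Sigma).\]

By Proposition \ref{prop:exp}, $\Sigma$ is stable. So there is $v>0$ with $Lv=0$; see \cite{FS}. Solve $(\frac\beta2-L)\psi_2=h$ with zero boundary values on an exhaustion of $\Sigma$. Since $\beta>0$, the solutions lie between $0$ and a fixed multiple of $v$. Outside a large ball $\psi_1$ is a positive supersolution, so there they are also bounded by a fixed multiple of $\psi_1$. In the limit we get a solution with $0\le\psi_2\le C\langle x\rangle^\beta$. Now apply Lemma \ref{lem:super} to $\psi_1+\psi_2$.
\end{proof}

\section{Induction}\label{sec:ind}
By (F3), a blow-up of a level set flow is contained in the level set flow of the blow-up. We name the situation in which nothing is lost.

\begin{definition}\label{def:res}
A closed set $K$ is \emph{resolved at $x$} if there is $c>0$ such that every sequence $x_k\to x$, $r_k\to0$ has a subsequence with these properties: $K_k=(K-x_k)/r_k$ converges to a set $K'$; the flow $F_t(K')$ is $c$-regular; and each compact subset of the space-time interior of this flow lies in the flow of $K_k$ for large $k$.
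\end{definition}

By Proposition \ref{prop:reg}, the convergence $F_t(K_k)\to F_t(K')$ is then smooth, and $F_t(K)$ is regular near $x$. We write $D_K$ for the function $D$ associated with $F_t(K)$.

\begin{proposition}\label{prop:ind}
Let $\cC$ be an admissible cone with non-empty boundary.
\begin{itemize}
\item[(a)] $F_t(\cC)$ is $c$-regular for some $c>0$. Every sequence $z_k\in\R^N$ has a subsequence along which $\cC-z_k$ converges to some $K'$ and $F_t(\cC)-z_k\to F_t(K')$ smoothly.
\item[(b)] $F_t(\cC)$ has a $\beta$-barrier at $0$ for every $\beta\in(0,1)$, and also for $\beta=0$ if $\cC$ is strictly stable.
\item[(c)] Let a conical set $K$ have tangent cone $\cC$ at $x$, with a $C^{1,\alpha}$ chart $\Phi$. Then $K$ is resolved at $x$, and $F_t(K)$ has $\beta$-barriers at $x$ for the same $\beta$ as in (b). For $(y,t)$ near $(x,0)$,
\begin{equation}\label{rate}
|D_K(y,t)-D_\cC(\Phi(y),t)|\le C\sqrt t\,(|y-x|^2+t)^{\alpha/2}.
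\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
We use induction on the depth. At a boundary point $y$ outside the spine, the tangent cone of $\cC$ is admissible, strictly stable and of smaller depth. By the inductive hypothesis (c), $\cC$ is resolved at $y$, and its flow has a $0$-barrier there. At points $y\notin\pa\cC$ the set $\cC$ is trivially resolved.

\emph{Step 1: proof of (a).} A cone of depth $1$ is a half-space, for which (a) is clear. Let the depth be at least $2$. We may assume that the $z_k$ are orthogonal to the spine. If $|z_k|\to\infty$, then
\[\cC-z_k=(\cC-x_k)/r_k\qquad\text{with }x_k=z_k/|z_k|,\quad r_k=1/|z_k|.\]
A subsequence of $x_k$ converges to a point outside the spine. So Proposition \ref{prop:reg} gives the asserted convergence. In particular, $E(\cC)$ is a smooth domain far from the spine.

By Proposition \ref{prop:exp}, $\Sigma$ is smooth everywhere. Equation \eqref{expander} has no compact solutions, as one sees at a point farthest from the origin. So each component of $\Sigma$ contains points arbitrarily far from the spine. Hence $E(\cC)$ lies on exactly one side of each component, and it is a smooth domain. This settles the convergence for bounded $z_k$. The ball conditions hold with a uniform radius, for otherwise some sequence $z_k\in\Sigma$ would have no smoothly convergent subsequence. All limits $F_t(K')$ are then $c$-regular as well.

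\emph{Step 2: proof of (b).} If $\cC$ is strictly stable, use Proposition \ref{prop:edge}. Otherwise its spine is trivial. Then $N\le7$, and Proposition \ref{prop:vertex} applies.

\emph{Step 3: proof of (c).} Let $x=0$, $x_k\to0$, $r_k\to0$ and $z_k=\Phi(x_k)/r_k$. The maps
\[y\mapsto r_k^{-1}\Phi(x_k+r_ky)-z_k\]
converge locally in $C^1$ to the identity. Along the subsequence from (a), $K_k$ and $\cC-z_k$ therefore have the same limit $K'$. Apply Proposition \ref{prop:lower} with $G_t=F_t(\cC)$ and $\beta=\alpha$. Since $\omega\to0$ at $(0,0)$, we obtain the inclusion required in Definition \ref{def:res}. So $K$ is resolved at $0$.

Now $F_t(K_k)$ and $F_t(\cC)-z_k$ converge smoothly to the same flow. The sequences were arbitrary, so \eqref{moll} gives
\[\big[D_K-D_\cC(\Phi_t,t)\big]\to0\qquad\text{as }(y,t)\to(0,0).\]
Let $\phi$ be a $\beta$-barrier for $F_t(\cC)$, and put $\hat\phi(y,t)=\phi(\Phi_t(y),t)$. By the last display and \eqref{moll}, the operators of the two flows satisfy
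\[\sqrt t\,\cL_K\hat\phi=\sqrt t\,(\cL_\cC\phi)(\Phi_t,t)+o\big((|y|^2+t)^{\beta/2}\big).\]
Hence $2\hat\phi$ is a $\beta$-barrier for $F_t(K)$.

We may thus apply Proposition \ref{prop:lower} a second time, with $G_t=F_t(K)$, the map $\Phi^{-1}$ and the set $\cC$. Up to $\Phi$, each of the two flows contains the inner parallel set of the other at distance $C\sqrt t\,\omega$, where $\beta=\alpha$. Both flows are regular, and $\Phi$ changes distances at scale $\sqrt t$ by a factor $1+O(\omega)$. This gives \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (F2), $\pa F_t(K)\subset(\pa K)^{+\sqrt{2nt}}$. So the regularity in (i) follows from Propositions \ref{prop:ind} and \ref{prop:reg} and the compactness of $\pa K$. Each point of $\pa K$ is a limit of interior and of exterior points, and these remain so for a short time. This gives the Hausdorff convergence. Assertion (ii) is the case $x_k=x$ of the smooth convergence.

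If $F_1(\pa\cC_x)=E(\cC_x)\cap E(\cC_x^*)$ contains a ball, then (ii) for $K$ and $K^*$ shows that $F_t(K)\cap F_t(K^*)$ contains a ball for all small $t$.

Assume that this happens for no $x$. Then $D_{\cC_x^*}=-D_{\cC_x}$. By \eqref{rate} for $K$ and $K^*$, near each $x\in\pa K$ we have
\begin{equation}\label{gap}
e(y,t):=t^{-1/2}|D_K+D_{K^*}|\le C_x\,(|y-x|^2+t)^{\alpha_x/2}.
\end{equation}
At each $x\in\pa K$ take an $(\alpha_x/2)$-barrier for $F_t(K)$. Choose finitely many of them, $\phi_i$, with centers $x_i$ and weights $\omega_i$. Choose cut-off functions $\chi_i\ge0$, supported in their domains, with $\sum\chi_i\ge1$ on a compact neighborhood $U$ of $\pa K$. Put
\[\phi=\sum\chi_i\phi_i,\qquad\Omega=\sum\chi_i\omega_i.\]
On $U$ we have $\Omega\ge t^{1/4}$ for $t\le1$, while derivatives of the $\chi_i$ contribute $O(\sqrt t)$ to $[\phi]$ and to $\sqrt t\,\cL\phi$. After decreasing $T$, it follows that on $U\times(0,T]$
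\[
\phi\ge c'\sqrt t\,\Omega,\qquad[\phi]\le C\Omega,\qquad\sqrt t\,\cL\phi\ge\Omega/2\ \text{ where }|D_K|\le c'\sqrt t.
\]
By Lemma \ref{lem:taylor} and (F4), $Z^\eps=\{D_K+\eps\phi\le0\}$ is a subflow on $(0,T]$ for all small $\eps>0$.

Next, $e/\Omega\to0$ uniformly on $U$ as $t\to0$. Indeed, let $(y_k,t_k)\to(x,0)$. If $x\notin\pa K$, then $e(y_k,t_k)=0$ for large $k$. Otherwise pick $i$ with $\chi_i(x)>0$. If $x\ne x_i$, then $\Omega$ is bounded below along the sequence and $e\to0$. If $x=x_i$, then \eqref{gap} reads $e\le C\omega_i^2$.

Consequently $Z^\eps_t$ and $F_t(K^*)=\{D_{K^*}\le0\}$ are disjoint for all sufficiently small $t$. Their boundaries are compact, so their distance is positive. By (F2) they stay disjoint up to time $T$. Letting $\eps\to0$, we see that $F_t(K^*)$ misses the interior of $F_t(K)$. With (F1) this proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
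By means of the charts, each iterated tangent cone of $\cC_x$ at non-zero points is a linear image of tangent cones of $K$ at points different from $x$ and arbitrarily close to $x$. The two conditions in the corollary are invariant under linear isomorphisms and under $\cC\mapsto\cC^*$. If all depths are at most $7$, Lemma \ref{lem:examples} shows that the tangent cones of $K$ and $K^*$ are admissible.

The bound on the depth of a strictly stable cone was used only to know that $\Sigma$ is smooth. For a Lipschitz epigraph this holds in all dimensions: there is a smooth graphical expander \cite{EH1}, and comparison with its vertical translates by (F2) identifies it with $F_1(\pa\cC)$. So the proof covers Lipschitz epigraphs of any depth. Finally, in $\R^3$ the tangent cones of a cone at non-zero points always have depth at most $2$.
\end{proof}

\section{Counterexamples}\label{sec:ex}
\subsection{Double cones}
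For $a>0$ let
\[\cC_a=\{(y,z)\in\R^2\times\R:|y|\le a|z|\}.\]
This cone is admissible in $\R^3$, so its flow is regular. The flows of its two halves form at time $1$ the set $Q_a=\{|z|\ge g_a(|y|)\}$, where $g_a$ describes the graphical expander of \cite{EH1}. The function $g_a$ has bounded first and second derivatives. By the strong maximum principle, $\min g_a>0$, and $Q_{a'}$ lies in the interior of $Q_a$ for $a'<a$.

We also use the connected expanders of \cite{ACI}; see also \cite{Hel,IlmL}. For each $r>0$ there is a smooth expander $\Sigma_r=\{|y|=u_r(z)\}$, where $u_r$ is even, $u_r(0)=r$ and $u_r'>0$ on $(0,\infty)$. It is asymptotic to $\pa\cC_{a(r)}$ for some $a(r)\in(0,\infty)$.

Let $S$ be the set of $a$ for which $E(\cC_a)$ meets the plane $\{z=0\}$. By (F1), $S$ is closed upwards and contains every $a(r)$. By (F2) and (F3), $S$ is closed in $(0,\infty)$. For the same reason it does not accumulate at $0$, since the level set flow of a line in $\R^3$ is empty. Thus $S=[a_*,\infty)$ with $a_*>0$.

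If $a<a_*$, the flow of $\cC_a$ splits into two subflows, so $E(\cC_a)=Q_a$. On the other hand, $E_*=E(\cC_{a_*})$ is a smooth domain, symmetric in $z$, which meets $\{z=0\}$. So it has interior points on this plane. Since $E(\cC_{a_*}^*)$ contains the complement of $Q_{a_*}$, the cone $\pa\cC_{a_*}$ fattens.

Write points of $\R^N$ as $(y,z,s)$ with $s\in\R^{N-3}$. For a smooth function $a(s)$ with values in $(0,a_*]$ let
\[K=\{|y|\le a(s)|z|\}\cap\bar B_1 .\]
The substitution $z\mapsto a(s)z$ straightens the first set, and all its strata are transversal to $\pa B_1$. So $K$ is conical with smooth charts. Its tangent cones are half-spaces, wedges, and products of some $\cC_a$ with $\R^{N-3}$ or with a half-space of $\R^{N-3}$.

\subsection{Proof of Theorem \ref{thm:ex}}
For $K=K_1$ we take $a(s)=a_*/(1+|s|^2)$. The tangent cone at the origin is $\cC_{a_*}\times\R^{N-3}$, whose boundary fattens. In Steps 1--3 we show that $F_t(K_1)$ misses $\{z=0\}$ for all $t>0$.

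\emph{Step 1.} We claim that there are $c_1,C>0$ such that
\begin{equation}\label{pinch}
(y,z,s)\in F_t(K_1),\quad|z|\le c_1\sqrt t\qquad\Longrightarrow\qquad|y|+|s|\le C\sqrt t.
\end{equation}
The bound on $y$ follows from (F2). Let $G_t=\sqrt t\,Q_{a_*}^*\times\R^{N-3}$, which is a regular flow. Fix $s_0\ne0$ and consider the subflow $Z_t$ from \eqref{flat} with $p=(0,0,s_0)$ and $\delta=|s_0|/2$. Near $\bar B_\delta(p)$ we have $a(s)\le a'$ for some $a'<a_*$.

Suppose that $(y_k,z_k,s_k)\in Z_{t_k}\cap F_{t_k}(K_1)$ with $t_k\to0$. Then $(y_k,z_k)$ is within $O(\sqrt{t_k})$ of both $\cC_{a'}$ and $\cC_{a_*}^*$, and hence of the origin. Rescale by $\sqrt{t_k}$ around $(0,0,s_k)$. By (F3) we find a point of $E(\cC_{a'})\cap Q_{a_*}^*=Q_{a'}\cap Q_{a_*}^*$, but this set is empty. So $Z_t$ and $F_t(K_1)$ are disjoint for small $t$, and by (F2) for all $t\le\delta^2$.

For small $c_1$ the function $D$ of $G_t$ satisfies $D\le-c_1\sqrt t$ on $\{|z|\le c_1\sqrt t\}$. At the points $(y,z,s_0)$ of this slab with $|y|\le C\sqrt t$, the cut-off term in \eqref{flat} is below $c_1\sqrt t$ as soon as $\delta/\sqrt t$ exceeds a constant independent of $s_0$. These points then lie in $Z_t$. This proves \eqref{pinch}.

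\emph{Step 2.} Let $X$ be the closure of $\bigcup_{t>0}t^{-1/2}F_t(K_1)$, and let $P\subset\R^3$ be the closure of its projection along $s$. By (F3) and (F5), both $X$ and $P$ satisfy $(V_0)$. Moreover $P\subset E_*$. Comparison with large spheres gives $|z|\ge|y|/a_*-o(1)$ on $P$ at infinity. Assume that $P$ meets $\{z=0\}$, and let $r$ be the maximum of $|y|$ on the intersection. By \eqref{pinch}, it is attained at a point of $X$.

Suppose that $r>0$. Write the domain bounded by $\Sigma_r$ as $\{|z|\ge g(|y|)\}$, with $g=0$ on $[0,r]$. Comparison with spheres gives $g(\rho)\le\rho/a(r)+o(1)$ as $\rho\to\infty$, and $a(r)\ge a_*$. So if $g(|y|)-|z|$ had a positive supremum $m$ on $P$, it would be attained. At a maximum point $|y|>r$, and hence $z\ne0$, say $z>0$. There $P$ is touched by the domain $\{z\ge g-m\}$, whose boundary satisfies
\[H+\tfrac12x\cdot\nu=\tfrac m2\,|\nu\cdot e_z|>0.\]
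This contradicts $(V_0)$. Thus $X$ lies on one side of $\Sigma_r\times\R^{N-3}$ and touches it. By (F5), $X$ contains $\Sigma_r\times\R^{N-3}$, which contradicts \eqref{pinch}.

\emph{Step 3.} It remains to exclude $r=0$. By $(V_0)$, the set $P$ is not contained in the $z$-axis near the origin. So $g_{a_*}(|y|)-|z|>0$ at some point of $P$ with $y\ne0$. Put
\[g=g_{a_*}+\eps h,\qquad h(\rho)=\log\frac\rho{1+\rho}<0.\]
For all small $\eps$, the function $g(|y|)-|z|$ has a maximum $m\ge m_0>0$ on $P\cap\{y\ne0\}$, with $m_0$ independent of $\eps$. At the maximum point $z\ne0$. With $\rho=|y|$, condition $(V_0)$ gives
\[
\frac{g''}{1+g'^2}+\frac{g'}\rho+\frac{\rho g'-g+m}2\le0 .
\]
We subtract the equation of $g_{a_*}$ and use
\[h'=\frac1{\rho(1+\rho)},\qquad h''\ge-\frac{h'}\rho-\frac1\rho,\qquad\rho h'-h\ge0.\]
The result is
\[
\frac{m_0}2+\frac{\eps}{\rho^2(1+\rho)}\,\frac{g'^2}{1+g'^2}\le\frac{C\eps}\rho .
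\]
The first term forces $\rho\le C\eps$. Then $g'$ is bounded below by a positive constant, and the second term is at least $c'\eps/\rho^2$. For small $\eps$ this is a contradiction.

So $F_t(K_1)$ misses $\{z=0\}$. It therefore equals $F_t(K^+)\cup F_t(K^-)$, where $K^\pm=K_1\cap\{\pm z\ge0\}$. In particular,
\[t^{-1/2}F_t(K_1)\subset Q_{a_*}\times\R^{N-3},\]
which is a proper closed subset of $E_*\times\R^{N-3}$. Since $K_1^*\subset(K^\pm)^*$, (F1) also gives
\[F_t(\pa K_1)\subset F_t(\pa K^+)\cup F_t(\pa K^-).\]
The tangent cones of $K^\pm$ are convex. So they are Lipschitz epigraphs and their boundaries do not fatten. By Corollary \ref{cor}, the right-hand side is a union of two smooth hypersurfaces for small $t$. This proves (i).

\emph{Step 4.} For $K=K_2$ choose $a$ such that $a(s)=a_*$ exactly when $s=0$ or $4^{-j}\le|s|\le2\cdot4^{-j}$ for some $j\ge1$.

Fix $j$. Near a point $p=(0,0,s)$ with $|s|=\frac32\,4^{-j}$, the set $K_2$ coincides with $\cC_{a_*}\times\R^{N-3}$. Apply \eqref{flat} to $G_t=\sqrt t\,E_*\times\R^{N-3}$ with a small $\delta$. The resulting subflow starts in $K_2$. Hence, for small $t$, the set $F_t(K_2)\cap\{z=0\}$ contains a point with $|s|=\frac32\,4^{-j}$.

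On the sphere $|s|=3\cdot4^{-j}$ we have $a<a_*$. Rescaling as in Step 1 shows that, for small $t$, the set $F_t(K_2)\cap\{z=0\}$ contains no point with $|s|=3\cdot4^{-j}$. So the number of components of $F_t(K_2)\cap\{z=0\}$ tends to infinity as $t\to0$.

Suppose that $F_t(K_2)$, $0<t\le T$, were a smooth family of smooth domains. By symmetry, the outer normal at a boundary point in $\{z=0\}$ lies in this hyperplane. The intersection is thus transversal, and its number of components is finite and independent of $t$. This contradiction proves (ii). \qed

\appendix
\section{The outermost expander}
The following statement goes back to Ilmanen \cite{IlmL}; for smooth links see \cite[Theorem 8.21]{CCMS}. We need it for singular links and include a proof.

\begin{proposition}\label{prop:exp}
Let $\cC$ be a closed cone of depth at most $7$. Then $\Sigma(\cC)$ is a smooth, properly embedded, possibly empty solution of \eqref{expander}. If $N\le7$, it is stable, that is, $-L\ge0$ on $C^\infty_c(\Sigma)$ with respect to the weight $w=e^{|x|^2/4}$.
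\end{proposition}
\begin{proof}
Splitting off a Euclidean factor, we may assume $3\le N\le7$. Let $E=E(\cC)$, $\eps\in(0,1)$, $R=1/\eps$ and $O=E^{+\eps}$. As a union of translates of $E$, the set $O$ satisfies $(V_{\eps/2})$. Let $P_w$ be the $w$-weighted perimeter in $B_{R+1}$. Let $Y$ minimize
\[P_w(Y)-\eps\int_{Y\cap B_R}w\]
among the sets that contain $O$ and agree with $O$ outside $B_R$. We identify $Y$ with its support.

\emph{Step 1: regularity.} We argue as in \cite{BM}. Let $Y'$ differ from $Y$ in a compact subset of $B_R$, and let $B=B_\eps(y)$ with $y\in E$. The divergence theorem for the field $w(x)(x-y)/\eps$ on $B\setminus Y'$ gives
\[P_w(Y'\cup B)\le P_w(Y')+\Lambda|B\setminus Y'|,\qquad\Lambda=\Lambda(\eps).\]
Adding countably many such balls, we obtain the same inequality with $O$ in place of $B$. As $Y'\cup O$ is a competitor, $P_w(Y)\le P_w(Y')+\Lambda'|Y\triangle Y'|$. So $Y$ is an almost minimizer of perimeter in $B_R$. Since $N\le7$, its boundary is a $C^{1,1/2}$ hypersurface there \cite{Tam}. Its weak mean curvature is bounded, so it is of class $C^{1,\gamma}$ for all $\gamma<1$.

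\emph{Step 2: no contact.} Suppose that $p\in\pa Y\cap O\cap B_R$, and write $Y=\{x_N\le u(x')\}$ near $p$. Outward variations are allowed, so $H+\frac12x\cdot\nu\ge\eps$ weakly. Here $H=-\operatorname{div}b(\nabla u)$ with $b(\xi)=\xi/\langle\xi\rangle$. Let $u_\ell=u*\eta_\ell$. A Taylor expansion of $b$ around $\nabla u_\ell(x')$, as in the commutator estimate of \cite{CET}, gives
\[\operatorname{div}\big(b(\nabla u)*\eta_\ell\big)-\operatorname{div}b(\nabla u_\ell)=O(\ell^{2\gamma-1}).\]
Taking $\gamma>1/2$, we see that the graph of $u_\ell$ satisfies $H+\frac12x\cdot\nu\ge\eps-o(1)$. For $\tau>0$ the function $x_N-u_\ell(x')-\tau|x'-p'|^2$ has local maxima on $O$ that tend to $p$ as $\ell\to0$. Then $(V_{\eps/2})$ yields $\eps-C\tau\le\eps/2$, which is false for small $\tau$. Hence $\pa Y\cap B_R$ misses $O$. It is a smooth stable solution of $H+\frac12x\cdot\nu=\eps$.

\emph{Step 3: confinement.} The set $Y$ satisfies $(V_\eps)$ everywhere. At points of $O$ this follows from $O\subset Y$. At other points it follows from minimality, because small caps may be removed from $Y$. Consequently, a moving domain that contains $\sqrt t\,Y$ up to a first contact has outer normal velocity at most $-H+\eps/\sqrt t$ at the contact point.

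Let $\rho=\dist(y,\cC)>2n+5$. For $0<t\le1$ consider the ball around $y$ of radius $\rho-1-(2n+3)\sqrt t\ge1$. It misses $\sqrt t\,Y$ for small $t$, since $Y\setminus O$ is bounded. A first contact would give
\[\frac{2n+3}{2\sqrt t}\le n+\frac\eps{\sqrt t},\]
which is false. So $y\notin Y$, and $Y\subset\cC^{+(2n+5)}$.

\emph{Step 4: the limit.} Comparing $Y$ with its union with a ball gives local area bounds that are uniform in $\eps$. In the metric $w^{2/n}|dx|^2$, the hypersurface $\pa Y\cap B_R$ is stable with prescribed mean curvature $\eps w^{-1/n}$. For $n\le6$, such embedded hypersurfaces with bounded area have interior curvature bounds; see \cite{SS} and \cite[Section 3]{ZZ}.

Along a sequence $\eps\to0$, the boundaries thus converge locally smoothly, possibly with multiplicity, to an embedded stable expander $\Sigma'$. The sets $Y$ converge to the union $Y_0$ of $\Sigma'$ and some components of its complement. This set satisfies $(V_0)$ and $E\subset Y_0\subset\cC^{+(2n+5)}$. By (F5) and (F1), $Y_0=E$. So $\pa E$ is a union of components of $\Sigma'$.
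\end{proof}

\section{Regularity at resolved points}
We approximate the level set flow from outside by Brakke flows, as in \cite{HW2}. Let $W$ be a compact smooth domain and $s\ge0$. Elliptic regularization \cite{Ilm} provides an integral Brakke flow $(\mu_t)_{t\ge s}$ with $\mu_s=\cH^n\llcorner\pa W$, and an $L^1$-continuous family of sets $W_t$ with $W_s=W$ and $\mu_t\ge|\nabla1_{W_t}|$ for almost all $t$.

The space-time support of $\mu$ is a subflow, and $1_{W_t}$ is locally constant off it. So the union of the support with $\{1_{W_t}=1\}$ lies in $F_{t-s}(W)$, and its union with $\{1_{W_t}=0\}$ lies in $F_{t-s}(W^*)$. These Brakke flows are unit-regular. Hence, if a sequence of them converges weakly to a smooth flow with multiplicity one, the convergence is smooth; see \cite{Wh1} and \cite[Section 4]{SW}.

\begin{proposition}\label{prop:reg}
Let $K$ be conical and resolved at $x$. Then, along the subsequences in Definition \ref{def:res}, $F_t(K_k)\to F_t(K')$ smoothly on $\R^N\times(0,\infty)$. In particular, $F_t(K)$ is regular near $x$.
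\end{proposition}
\begin{proof}
Let $x=0$. For small $\theta,s>0$ put $\ell=\theta\sqrt s$ and $h=\dist(\cdot,F_s(K))*\eta_\ell$. Let $b\ge0$ be smooth and proper with $b=0$ on $B_R$, $R\ge1$. Let $W$ be the sublevel set of $h+b$ at a regular value in $[2\ell,3\ell]$. Then
\[F_s(K)^{+\ell}\cap B_R\subset W\subset F_s(K)^{+4\ell}.\]
By (F2) and (F3) we can take $R$ so large that $F_{t-s}(W^*)$ misses $F_t(K)\cap\bar B_1$ for $s\le t\le1$. We call the resulting pair $(\mu_t,W_t)$ a \emph{$(\theta,s)$-flow}. Both $W_t$ and the support of $\mu$ lie in $F_{t-s}(F_s(K)^{+4\ell})$. In $B_1$, the set $F_t(K)$ lies in $W_t$ and misses the support.

Let $v_n$ be the volume of the unit $n$-ball. Fix $\rho>0$ so small that the boundary of any domain with interior and exterior balls of radius $c$ has two properties. Its area is at most $\frac54v_n\rho'^n$ in any ball of radius $\rho'\le2\rho$, and at least $\frac78v_n\rho^n$ in any ball of radius $\rho$ centered on it. Call a flow \emph{simple at $(y,r)$} if
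\[\mu_{r^2}(B_{\rho r}(y))\le\tfrac32v_n(\rho r)^n.\]

\emph{Step 1.} Let $\theta_k\to0$, $x_k\to0$, $\sqrt{s_k}\le r_k\to0$ and $R_k\to\infty$, and let $(x_k,r_k)$ be a subsequence as in Definition \ref{def:res}. Consider $(\theta_k,s_k)$-flows that are simple at $(y,r_k)$ for all $y\in B_{R_kr_k}(x_k)$. We claim that, rescaled by $r_k$ around $x_k$, they converge smoothly to $F_t(K')$ for $t>1$.

We may assume that $s_k/r_k^2\to\sigma\in[0,1]$. By (F3), the upper limit of the rescaled initial sets lies in $F_\sigma(K')$. So the upper limits of the rescaled sets $W_t$ and of the supports lie in $F_t(K')$. Combine this with the inclusion in Definition \ref{def:res}. It follows that the supports accumulate only on $\pa F_t(K')$, and that $W_t\to F_t(K')$ in $L^1_{\rm loc}$.

Simplicity gives local mass bounds at time $1$. So a subsequence converges, for $t\ge1$, to an integral Brakke flow $\mu'$ \cite{Ilm}. By Brakke's perpendicularity theorem \cite{Bra} and the constancy theorem, for almost every $t$ the measure $\mu'_t$ has a constant integer multiplicity $m(t)$ on each component of $\pa F_t(K')$. Lower semicontinuity of perimeter gives $m\ge1$.

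Brakke's inequality excludes upward jumps of the mass, so $m$ is essentially non-increasing. If $m\ge2$ on a set of times of positive measure, then $\mu_1'(B_\rho(y))\ge\frac74v_n\rho^n$ for $y$ on the corresponding component at time $1$. This contradicts simplicity. Hence $m=1$, and the claim follows.

Arguing by contradiction, we obtain $\delta>0$ with the following property. Let $\theta,|y|,r\le\delta$ and $r\ge\sqrt s$. If a $(\theta,s)$-flow is simple at $(y',r)$ for all $y'\in B_{r/\delta}(y)$, then it is simple at $(y,2r)$.

\emph{Step 2.} For each small $\theta$ there is $\delta_\theta\in(0,\delta)$ such that every $(\theta,s)$-flow is simple at $(y,\sqrt s)$ whenever $|y|,\sqrt s\le\delta_\theta$. Indeed, let $y_k\to0$ and $s_k\to0$. Along a subsequence, the rescaled functions $h$ converge smoothly to $\dist(\cdot,F_1(K'))*\eta_\theta$. Where this limit has values in $[2\theta,3\theta]$, it is a mollification of the smooth signed distance. Its level sets there are normal graphs over $\pa F_1(K')$ with $C^1$-norm $O(\theta)$. This gives the area bound.

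We now iterate Step 1. In reaching the scale $r=2^j\sqrt s$ we lose a radius of at most $r/\delta$. So the flow is simple at $(y,r)$ whenever $r=2^j\sqrt s\le\delta\delta_\theta/2$ and $|y|\le\delta_\theta/2$.

\emph{Step 3.} Let $(x_k,r_k)$ be as in Definition \ref{def:res}. Choose $\theta_k\to0$ so slowly that $|x_k|+\sqrt{r_k}\le\delta\delta_{\theta_k}/2$ for large $k$. By Step 2, the claim of Step 1 applies to $(\theta_k,4^{-j}r_k^2)$-flows, for any choice of $j=j_k$. So, on a given compact subset of $\R^N\times(1,\infty)$, their rescalings are bounded by normal graphs over $\pa F_t(K')$. Each $C^l$-norm of these graphs tends to $0$ as $k\to\infty$, uniformly in $j$.

Fix a large $k$ and let $j\to\infty$, so that $s\to0$. In $B_1$ the sets $W_t$ lie between $F_t(K)$ and $F_{t-s}(K^{+C\sqrt s})$. By (F3) they converge to $F_t(K)$. Hence $F_t(K_k)$ is bounded by a graph with the same estimates. This proves smooth convergence for $t>1$. Replacing $r_k$ by $\eps r_k$ gives it for all $t>0$. The last assertion follows by contradiction, taking $r_k=\sqrt{t_k}$ at points $(x_k,t_k)\to(0,0)$ where $(c/2)$-regularity fails.
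\end{proof}

\end{document}
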